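# An adiabatic theorem for gapless interacting fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a many-body adiabatic theorem without a spectral gap. It covers the half-filled honeycomb Hubbard model and all weak finite-range interactions with the same symmetries. The coupling is independent of the volume and of the driving rate, and the protocol is any smooth function. Local observables follow the instantaneous ground state uniformly in the volume. On a torus of side $L$, a smoothly stopped ramp of duration $\tau$ reaches the final ground state with norm error $O(L\tau^{-2+\epsilon})$, and the exponent $2$ is optimal. The proof extends the method of Porta and Singh: rotate the dynamics to imaginary time, then use a cancellation of fermion loops to improve on power counting.

## 1. Introduction

Does a slowly driven, extended, interacting system follow its ground state when there is no spectral gap? The best previous results are the following.

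* Avron and Elgart [AE] removed the gap condition for a differentiable family of eigenprojections in a fixed Hilbert space. Their theorem is not uniform in the volume.
* Bachmann, De Roeck and Fraas [BDF] and Monaco and Teufel [MT] proved volume-uniform theorems for gapped systems. The extensions in [T, HT] still need a gapped reference Hamiltonian, at least in the bulk.
* Greenblatt, Lange, Marcelli and Porta [GLMP] introduced a Wick rotation of the whole Duhamel series, for switch functions that are Laplace transforms. They deduced an adiabatic theorem for weakly interacting gapped fermions. Of metals and semimetals they write that "one does not expect an adiabatic theorem to hold".
* Porta and Singh [PS] combined this rotation with a loop cancellation to justify linear response for gapless free fermions in one dimension. Porta, Scola and Singh [PSS] added interactions. In both papers the strength of the drive vanishes with its rate, and [PSS] notes that "no adiabatic theorem is available".

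The obstruction can be real: in gapless bosonic systems the adiabatic and thermodynamic limits need not commute [PG]. We prove that they commute for symmetric ramps of an interacting Dirac semimetal. To my knowledge this is the first volume-uniform adiabatic theorem for a non-integrable gapless lattice model with a drive of fixed strength.

### The model

Consider spin-$\frac12$ fermions on the honeycomb lattice modulo $L$ times its Bravais lattice. Throughout, $3\nmid L$, and $L$ is larger than a fixed multiple of the interaction range. Let $h$ be minus the adjacency matrix and $H_0$ its second quantization. The ground state $\Omega_0$ of $H_0$ is unique, with gap of order $1/L$. We add a constant so that $H_0\Omega_0=0$.

An interaction is *symmetric* if it is invariant under

* all isometries of the lattice,
* global $U(2)$ transformations, and
* the particle–hole map $c_x\mapsto(-1)^xc_x^*$, where $(-1)^x$ is the sublattice sign.

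Fix a range. The traceless symmetric interactions of that range form a finite-dimensional complex space $\mathcal W$. Fix an $L$-independent norm on it with $|W^*|=|W|$. The space contains the Hubbard term $\sum_x(n_{x\uparrow}-\frac12)(n_{x\downarrow}-\frac12)$. Within the range, it also contains extended Hubbard terms, Heisenberg exchange, and symmetric hopping between the two sublattices. For small Hubbard coupling the ground state is known to remain a gapless semimetal [GM].

A *protocol* is a smooth self-adjoint function $V:\mathbb R\to\mathcal W$ that is constant on $(-\infty,0]$ and satisfies $\sup|V|\le r_0$. Its derivatives need not be small. It is *flat at $u$* if all its derivatives vanish at $u$. Let
$$i\partial_t\psi(t)=\big(H_0+V(t/\tau)\big)\psi(t),$$
where $\psi(0)$ is the normalized ground state of $H_0+V(0)$. We use the Fubini–Study distance $\operatorname{dist}(\psi,\psi')=\arccos\frac{|\langle\psi,\psi'\rangle|}{\|\psi\|\|\psi'\|}$.

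**Theorem 1.** There is $r_0>0$, depending only on $\mathcal W$, with the following properties. For self-adjoint $W\in\mathcal W$ with $|W|\le r_0$, the operator $H_0+W$ has a unique ground state $\Omega_W$. For every protocol and every $\epsilon>0$ there is $C$ such that, for all $L$, all $\tau\ge1$ and all $u\in[0,1]$:

(a) $\operatorname{dist}(\psi(u\tau),\Omega_{V(u)})\le CL/\tau$.

(b) If $V$ is flat at $u$, then $\operatorname{dist}(\psi(u\tau),\Omega_{V(u)})\le CL\tau^{-2+\epsilon}$.

If $\mathcal W$ contains third-neighbour hopping, the exponent $2$ in (b) cannot be increased.

**Theorem 2.** For every protocol and every $\epsilon>0$ there is $C$, independent of $L$, $\tau\ge1$ and $u\in[0,1]$, such that
$$\big|\langle\psi(u\tau),O\psi(u\tau)\rangle-\langle\Omega_{V(u)},O\,\Omega_{V(u)}\rangle\big|\le C\|O\|\,\tau^{-1/6+\epsilon}$$
for every $O$ supported in a ball of radius $\tau^{2/3}$. If $V$ is flat at $u$, the bound is $C\|O\|\tau^{-1/2+\epsilon}$ and the radius may be $\tau$. Both states converge as $L\to\infty$, and the same bounds hold in infinite volume.

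By Theorem 1(b), the interacting ground state can be prepared from the free one in time $L^{1/2+\epsilon}$. This is much shorter than the inverse gap of $H_0$, which is of order $L$.

The results are restricted to weak, symmetric interactions at zero temperature. They do not cover Fermi surfaces, and I do not claim that the exponents in Theorem 2 are optimal.

### Method

In [GLMP, PS], the drive $e^{\eta t}$ becomes the Euclidean coupling $e^{\eta(t-is)}$. We replace it by an almost analytic extension of the protocol, in the sense of Hörmander. The resulting error is a Euclidean two-point function.

Power counting bounds the norm error only by $L/\tau$. This is of order one exactly at the size of the light cone, so it says nothing about the thermodynamic limit. As in [PS], the leading fermion loops cancel, and this supplies the missing power.

Sections 2 and 3 derive the theorems from one Euclidean estimate, which Sections 4–6 prove. Constants $C,c>0$ may change from line to line. They never depend on $L$, $\tau$ or a scale index.

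## 2. Wick rotation for smooth protocols

A *coupling* is a function $\lambda:\mathbb R\to\mathcal W$ with
$$\|\lambda\|=\sup|\lambda|+\operatorname{Var}\lambda<\infty .$$
We always take the right-continuous version. Couplings need not be self-adjoint. For compactly supported $\lambda$ put
$$Z(\lambda)=\big\langle\Omega_0,\mathcal Te^{-\int(H_0+\lambda(s))ds}\,\Omega_0\big\rangle ,$$
where $\mathcal T$ places later times to the left. Write $\partial_w$ for the derivative in the direction $w$.

**Proposition 3.** There is $r>0$, independent of $L$, with the following properties.

(a) If $W=W^*$ and $|W|\le r/2$, the ground state of $H_0+zW$ is unique and real-analytic in $z\in[0,1]$.

(b) Let $\nu<4$ and $T\ge0$. Let $\lambda,w_+,w_-$ be compactly supported couplings with $\|\lambda\|\le r/2$ and $\operatorname{supp}w_\pm\subset\pm[T,\infty)$. Then $Z(\lambda)\ne0$ and
$$|\partial_{w_+}\partial_{w_-}\log Z(\lambda)|\le C_\nu L^2(1+T)^{-\nu}\|w_+\|\|w_-\| .$$

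Set $r_0=r/20$. For $\lambda$ compactly supported in $(-\infty,0]$, define
$$\Psi[\lambda]=\mathcal Te^{-\int_{-\infty}^0(H_0+\lambda(s))ds}\,\Omega_0 .$$
With $\Theta\lambda(s)=\lambda(-s)^*$ we have $\langle\Psi[\lambda'],\Psi[\lambda]\rangle=Z(\lambda+\Theta\lambda')$.

Let $P^\perp$ project onto the orthogonal complement of $\Psi[\lambda]$. If $\|\lambda\|\le r/4$ and $w$ is supported in $(-\infty,-T]$, Proposition 3(b) gives
$$\frac{\|P^\perp\partial_w\Psi\|}{\|\Psi\|}=\big(\partial_w\partial_{\Theta w}\log Z(\lambda+\Theta\lambda)\big)^{1/2}\le CL(1+T)^{-\nu/2}\|w\|. \tag{1}$$
The left side is the Fubini–Study speed in the direction $w$. Integrating along a segment, for $\|\lambda\|,\|\lambda'\|\le r/4$ we get
$$\operatorname{dist}(\Psi[\lambda],\Psi[\lambda'])\le CLT^{-\nu/2}\quad\text{if }\lambda=\lambda'\text{ on }(-T,0). \tag{2}$$

Fix a smooth nondecreasing function $\vartheta$ that equals $0$ below $-2$ and $1$ above $-1$. For $W=W^*$ with $|W|\le r_0$,
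$$\operatorname{dist}\big(\Psi[1_{s<0}\,\vartheta(s/T)W],\,\Omega_W\big)\le CLT^{-\nu/2}. \tag{3}$$
To see this, apply (2) with $\lambda'=1_{[-T',0)}W$ and let $T'\to\infty$. This proves (3) when $\langle\Omega_0,\Omega_W\rangle\ne0$. By Proposition 3(a), that condition holds for $zW$ for all but finitely many $z\in[0,1]$. Continuity gives the general case.

For a smooth function $W(t)$, define the almost analytic extension
$$\lambda_{t,T}(s)=1_{s<0}\,\vartheta(s/T)\sum_{n=0}^N\frac{(-is)^n}{n!}W^{(n)}(t).$$

**Lemma 4.** Let $\sigma\ge1$. Let $W(t)$ be self-adjoint on an interval $[t_0,t_1]$ of length at most $2\sigma$ and flat at $t_0$, with $|W|\le r_0$ and $|W^{(n)}|\le c_n\sigma^{-n}$. Let $\psi(t)$ be the evolution of $\Omega_{W(t_0)}$ under $H_0+W(t)$. Given $\epsilon>0$, take $\delta>0$ small, $N$ large and $T=\sigma^{1-\delta}$. Then
$$\operatorname{dist}(\psi(t),\Psi[\lambda_{t,T}])\le CL\sigma^{-2+\epsilon},$$
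where $C$ depends on $W$ only through finitely many $c_n$.

*Proof.* We may assume $\sigma$ is large. Then $\|\lambda_{t,T}\|\le3r_0+C\sigma^{-\delta}\le r/4$.

Translating a coupling on $s<0$ moves the endpoint of the Euclidean evolution. Hence the derivative of $\Psi[\lambda_{t,T}]$ in the direction $1_{s<0}\partial_s\lambda_{t,T}$ is $-(H_0+W(t))\Psi[\lambda_{t,T}]$. This gives the exact identity
$$\big(i\partial_t-H_0-W(t)\big)\Psi[\lambda_{t,T}]=\partial_w\Psi[\lambda_{t,T}],\qquad w=1_{s<0}(i\partial_t+\partial_s)\lambda_{t,T}.$$
The Taylor sum telescopes, so for $s<0$
$$w=\frac{\vartheta'(s/T)}T\sum_{n\le N}\frac{(-is)^n}{n!}W^{(n)}(t)+i\vartheta(s/T)\frac{(-is)^N}{N!}W^{(N+1)}(t).$$
The first term has norm at most $C/T$ and is supported in $s\le-T$. The second has norm at most $C\sigma^{-1-\delta N}$.

Let $\mathcal U(t)$ be the real-time propagator from $t_0$. By (1), the curve $\mathcal U(t)^*\Psi[\lambda_{t,T}]$ has length at most
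$$CL\big(\sigma T^{-1-\nu/2}+\sigma^{-\delta N}\big).$$
By (3), its initial point is within $CLT^{-\nu/2}$ of $\Omega_{W(t_0)}$. Take $\nu$ close to $4$. ∎

**Proof of Theorem 1.** We may assume $\tau$ is large. Apply Lemma 4 with $W(t)=V(t/\tau)$ and $\sigma=\tau$. At a flat point, (3) then gives (b).

For (a), cut $\lambda_{t,T}-1_{s<0}\vartheta(s/T)W(t)$ into its restrictions to $[-1,0)$ and to the intervals $[-2^{n+1},-2^n)$. These have norms at most $C/\tau$ and $C2^n/\tau$. By (1), the segment between the two couplings has length at most $CL\tau^{-1}\sum_{n\ge0}2^{n(1-\nu/2)}\le CL/\tau$. Now use (3).

For optimality, let $V(u)$ be third-neighbour hopping of amplitude $-v(u)$, where $v$ increases from $0$ to a small positive value and is flat at $1$. The dynamics splits into two-level systems. Use the coordinates of Section 4.3, with momentum $K+p$ and $z=p_1+ip_2$. The off-diagonal entry of the Bloch Hamiltonian is
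$$-\tfrac{3i}2(1-2v)z+\tfrac38(1+4v)\bar z^2+O(|z|^3).$$
Its phase $\Phi$ satisfies
$$\partial_v\Phi=\partial_v\frac{1+4v}{4(1-2v)}\,\operatorname{Re}\frac{\bar z^2}z+O(|z|^2).$$
This is comparable to $|p|$ for small $p$ in the sector $|\arg z|\le\pi/9$.

In the instantaneous eigenbasis, the transition amplitude has modulus $\frac12|\int\dot\Phi\,e^{i\kappa(t)}dt|+O(|p|^2)$, where the dynamical phase satisfies $|\kappa|\le C|p|\tau$. For $|p|\le c/\tau$ in the sector, the modulus is therefore at least $c|p|$. If $L\ge C\tau$, the product over these momenta shows that the final overlap is at most $e^{-cL^2\tau^{-4}}$. The distance is thus at least $c\min(1,L\tau^{-2})$. ∎

## 3. Proof of Theorem 2

Let $\omega_W^L$ be the ground-state functional on the torus of side $L$, and let $\omega^L(t)$ be the evolved state. Let $\|\cdot\|_R$ be the norm of a functional restricted to a ball of radius $R\ge1$, identified across tori. Below, $L\le L'$, and $\lesssim$ allows a factor $C_\epsilon L^\epsilon$ or $C_\epsilon\tau^\epsilon$. If an enlarged ball below does not fit in the torus, the bound claimed is trivial.

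**Light cone.** We use the Lieb–Robinson bound for bounded, finite-range, time-dependent fermionic interactions [BP1]. Evolve an even observable $O$, supported in a ball of radius $R$, for a time at most $\sigma$. The result differs by at most $\|O\|/L$ from its evolution under the terms inside the ball of radius $R'=C(R+\sigma+\log L)$. So, for even initial states and the same protocol on two tori,
$$\|\omega^L(t)-\omega^{L'}(t)\|_R\le\|\omega^L(0)-\omega^{L'}(0)\|_{R'}+2/L. \tag{4}$$

**Free ground states.** Gauge-invariant quasi-free states with one-particle density matrices $A,B$ differ in norm by at most $C\|A-B\|_1^{1/2}$. Indeed, their Slater purifications have overlap $\det X$, where $X=\sqrt A\sqrt B+\sqrt{1-A}\sqrt{1-B}$ is a contraction. By the Powers–Størmer inequality [PSt],
$$1-|\det X|^2\le2\operatorname{Re}\operatorname{tr}(1-X)=\|\sqrt A-\sqrt B\|_2^2+\|\sqrt{1-A}-\sqrt{1-B}\|_2^2\le2\|A-B\|_1 .$$

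Split the Fermi projection smoothly at energies of order $L^{-1+\epsilon}$. On either torus the low-energy part is positive, and by (9) below its trace on the ball is at most $CR^2L^{-2+2\epsilon}$. The other part has a kernel that decays faster than any power on the scale $L^{1-\epsilon}$. Its two periodizations therefore differ on the ball by $O(L^{-\infty})$. Hence
$$\|\omega_0^L-\omega_0^{L'}\|_R\lesssim R/L. \tag{5}$$

**Interacting ground states.** Suppose first that $L'\le2L$. Switch on $W$ smoothly in time $L^{2/3}$, starting from $\Omega_0$. Theorem 1(b), (4) and (5) give
$$\|\omega_W^L-\omega_W^{L'}\|_R\lesssim R/L+L^{-1/3}. \tag{6}$$
Summing over doublings of $L$ extends (6) to all $L'\ge L$. By (4), for $t\le\tau$,
$$\|\omega^L(t)-\omega^{L'}(t)\|_R\lesssim(R+\tau)/L+L^{-1/3}. \tag{7}$$
In particular, both thermodynamic limits exist.

**Flat points.** For $L\le2\tau^{3/2}$ use Theorem 1(b). For larger $L$, use (6) and (7) to pass to a torus with side between $\tau^{3/2}$ and $2\tau^{3/2}$. All errors are $\lesssim\tau^{-1/2}$.

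**General times.** Put $t=u\tau$ and $R=\sigma=\tau^{2/3}$. Choose admissible sides $L_1\asymp\tau^{5/6}$ and $L_2\asymp\tau^{7/6}$. Theorem 1(a) covers $L\le L_1$. Estimates (6) and (7) reduce $L\ge L_2$ to $L=L_2$. So let $L_1\le L\le L_2$.

Let $\tilde\omega^L$ be the state obtained from $\Omega_0$ by the shortened protocol
$$\vartheta\big((t'-t)/\sigma\big)V(t'/\tau),\qquad t-2\sigma\le t'\le t .$$
It has the same Taylor polynomial at $t'=t$ as the original protocol. Lemma 4, applied to both protocols, and (2) give
$$\|\omega^L(t)-\tilde\omega^L\|\lesssim L\sigma^{-2}\lesssim\tau^{-1/6}.$$
By (4) and (5), $\|\tilde\omega^L-\tilde\omega^{L_1}\|_R\lesssim\sigma/L_1\lesssim\tau^{-1/6}$.

Together with Theorem 1(a) and (6), these bounds show that consecutive states in the list
$$\omega^L(t),\quad\tilde\omega^L,\quad\tilde\omega^{L_1},\quad\omega^{L_1}(t),\quad\omega^{L_1}_{V(u)},\quad\omega^L_{V(u)}$$
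differ by $\lesssim\tau^{-1/6}$ in $\|\cdot\|_R$. ∎

## 4. Three tools

### 4.1 Locality from analyticity

A *density* is a series $F=\sum_{n\ge1}F_n$ with
$$F_n(\lambda;s)=\int M_n(du)\,[\lambda(s+u_1),\dots,\lambda(s+u_n)],$$
where $M_n$ is a finite measure on $\mathbb R^n$ with values in the $n$-linear forms on $\mathcal W$. Put $|u|=\max_i|u_i|$.

* $F$ has *size $B$ at radius $r'$* if $|F_n(\lambda;s)|\le B(\|\lambda\|/r')^n$. By Cauchy's estimate and right continuity, this holds if $\lambda\mapsto F(\lambda;\cdot)\in L^\infty$ is holomorphic and bounded by $B$ on $\|\lambda\|<r'$.
* $F$ has *range $\ell\ge3$* if $\int e^{|u|/\ell}|M_n|(du)\le\ell^{C_0n^2}$ for all $n$, with a fixed $C_0$.

The second condition is weak enough to be checked by counting Feynman graphs.

**Lemma 5.** Let $F$ have range $\ell$ and size $B\ge r'\ell^{-10}$ at radius $r'\le1$.

(a) Suppose $F$ vanishes on constant couplings. If $\|\lambda\|\le\kappa r'$ with $\kappa<1$, then
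$$\int|F(\lambda;s)|\,ds\le CB(1-\kappa)^{-4}\ell\log\ell ,$$
where $C$ depends only on $C_0$.

(b) If $\|\lambda\|\le r'/2$, $\|w_\pm\|\le1$ and $\operatorname{supp}w_\pm\subset\pm[T,\infty)$, then for every $N$
$$\int|\partial_{w_+}\partial_{w_-}F(\lambda;s)|\,ds\le C_{N,r'}\,B\,\ell\log\ell\,\Big(1+\frac T{\ell\log\ell}\Big)^{-N}.$$

(c) If $\lambda$ has compact support and $\|\lambda\|<r'$, then $\sum_n\int|F_n(\lambda;s)|ds<\infty$.

*Proof.* (a) Fix $n$ and put $R=(C_0+10)n^2\ell\log\ell$. Let $v_R(s)$ be the variation of $\lambda$ on $[s-R,s+R]$, so that $\int v_R\le2R\|\lambda\|$.

Let $\lambda^s$ equal $\lambda$ on that interval, extended by its endpoint values. Then $\|\lambda^s\|\le\|\lambda\|$, and $\lambda^s$ is within $2v_R(s)$ of the constant coupling $\lambda(s)$. Cauchy's estimate with radius $\kappa r'/n$ gives
$$|F_n(\lambda^s;s)|\le2enB\kappa^{n-1}v_R(s)/r' .$$
Also
$$|F_n(\lambda;s)-F_n(\lambda^s;s)|\le n\|\lambda\|^{n-1}\int_{|u|>R}v_{|u|}(s)\,|M_n|(du).$$
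Integrate both bounds over $s$ and use $\int_{|u|>R}|u||M_n|\le R\ell^{-10}$. This gives $\int|F_n|\le CnRB\kappa^n$. Sum over $n$.

(b) By Cauchy's estimate, $|\partial_{w_+}\partial_{w_-}F_n|\le CB(3/4)^n$. The supports force $|u|\ge T+|s|$, so the same quantity is at most $n^2\ell^{C_0n^2}e^{-(T+|s|)/\ell}$. Take the geometric mean, with weight $1/(2n^2\log\ell)$ on the second bound:
$$|\partial_{w_+}\partial_{w_-}F_n|\le CB(3/4)^{n/2}\exp\Big(-\frac{T+|s|}{2n^2\ell\log\ell}\Big).$$
Integrate over $s$ and sum over $n$.

(c) Use the same interpolation, with $|u|\ge\operatorname{dist}(s,\operatorname{supp}\lambda)$. ∎

### 4.2 One fermionic integration

Write $\xi=(s,x,\text{spin})$. A *potential* $U=\sum_mU^{(m)}$ is an even series in Grassmann fields $\bar\psi_\xi,\psi_\xi$ whose kernels are antisymmetrized complex measures. Put
$$\mathsf w_\ell(\xi_1,\dots,\xi_m)=e^{\operatorname{diam}\{s_i\}/2\ell}\,\big(1+\operatorname{diam}\{x_i\}/\ell\big)^2 .$$
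Let $|U^{(m)}|_\ell$ be the largest $L^\infty$ norm of a one-point marginal of $\mathsf w_\ell|U^{(m)}|$. Set $\|U\|_{\gamma,\ell}=\sum_m\gamma^m|U^{(m)}|_\ell$. We omit $\ell$ when there is no weight.

Let $\mathbb E_\Gamma$ be the Gaussian expectation defined by Wick's rule with covariance $\Gamma$. We say that $\Gamma$ has *determinant bound $\gamma$* if
$$\big|\det[\langle y_a,y_b'\rangle\Gamma(\xi_a,\xi_b')]_{a,b\le n}\big|\le\gamma^{2n}$$
for all $n$, all points, and all unit vectors $y_a,y'_b$. The next lemma is standard; compare [SW].

**Lemma 6.** Suppose $\Gamma$ has determinant bound $\gamma$, and its $\mathsf w_\ell$-weighted row and column integrals are at most $\alpha$. Suppose $\alpha\gamma^{-2}\|U\|_{6\gamma,\ell}\le\frac12$. Then the cumulant expansion of $-\log\mathbb E_\Gamma e^{-U(\psi+\cdot)}$ converges in the following sense. Its field-dependent part $U'$ satisfies $\|U'\|_{\gamma,\ell}\le2\|U\|_{6\gamma,\ell}$. The integrand of its constant part, with one leg of the first vertex pinned, obeys the same bound.

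*Proof.* We use the Battle–Brydges–Federbush formula [Le]. It writes the connected expectation of $p$ monomials as a signed sum over spanning trees of contractions. Each term is the product of the tree lines times a probability average of determinants, of the form above, in the remaining fields.

There are $(p-2)!/\prod(d_i-1)!$ trees with degrees $d_i$. A vertex with $m$ legs has at most $m!/(m-d_i)!$ choices of tree legs. Each other leg is external or lies in the determinant, so it contributes $2\gamma$.

The weight is submultiplicative along the tree, and integrating from the leaves gives $\alpha^{p-1}$. We have $\sum d_i=2p-2$ and $\sum_dd\binom md2^{m-d}=m3^{m-1}\le6^m$. So the $p$-th term is at most $(\alpha\gamma^{-2})^{p-1}\|U\|_{6\gamma,\ell}^p$. This also holds for $p=1$. Sum over $p$. ∎

### 4.3 Symmetric quadratic kernels

Put a site at the origin, with neighbours at the cube roots of unity $\delta_0,\delta_1,\delta_2$. Define Bloch matrices using the actual positions of the sites. The off-diagonal entry of $h(k)$ is $-\sum_je^{ik\cdot\delta_j}$.

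Let $\pm E(k)$ be the eigenvalues of $h(k)$ and $P_\pm(k)$ its eigenprojections. The function $E$ is comparable to the distance from the Dirac points $\pm K$, where $K=(0,4\pi/3\sqrt3)$. Since $3\nmid L$, the allowed momenta stay at distance at least $c/L$ from these points. The free covariance and the momentum count are
$$g(k;s)=e^{-E(k)|s|}\big(\theta(s)P_+(k)-\theta(-s)P_-(k)\big),\qquad\theta(0)=\tfrac12, \tag{8}$$
$$\#\{k:E(k)\le y\}\le CL^2y^2\quad(y>0). \tag{9}$$
Here $\theta$ is the step function.

For dyadic $\ell\ge1$, an *$\ell$-symbol* is a smooth function $\phi(k)$ supported in $1/\ell\le E\le5/\ell$, with $|\partial^\alpha\phi|\le C_\alpha\ell^{|\alpha|}$. On the infinite lattice, integration by parts gives
$$|\phi g(s,x)|+\ell\,1_{s\ne0}|\partial_s\phi g(s,x)|\le C\ell^{-2}(1+|x|/\ell)^{-5}e^{-3|s|/4\ell}. \tag{10}$$
On the torus one sums over images. We use the submultiplicative column norm
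$$[A]_\ell=\sup_{\xi'}\int\mathsf w_\ell(\xi,\xi')\,|A(d\xi,\xi')| .$$
By (10), $[\phi g]_\ell\le C\ell$.

For a two-point kernel, particle–hole symmetry means
$$q(\xi,\xi')=-(-1)^x(-1)^{x'}q(\xi',\xi). \tag{11}$$
The covariance $g$ has this and all the other symmetries.

**Lemma 7.** Let $q$ be a symmetric two-point kernel, not necessarily invariant under time translations. Let $\ell'$ be dyadic and $\bar q=|q|_{\ell'}$. Then $q$ is a sum of three symmetric kernels,
$$q=a+bh+\rho,$$
where $a,b$ are scalar kernels in time only, $a(s,s')=-a(s',s)$, and
$$|a|_{\ell'}\le\bar q,\qquad|b|_{\ell'}\le C\ell'\bar q,\qquad|\rho(k)|\le CE(k)^2\ell'^2\bar q. \tag{12}$$
Put $\mu(s)=\int a(s,ds')$. For every $\ell$-symbol $\phi$ with $\ell\ge\ell'$,
$$[a\phi g]_\ell\le C(\ell'\bar q+\|\mu\|_1),\qquad[bh\phi g]_\ell\le C\ell'\bar q,\qquad[\rho\phi g]_\ell\le C\ell'^2\bar q/\ell. \tag{13}$$
At fixed $k$, the bounds (13) hold for the unweighted column norm in time, with $\phi=1$ and $\ell=1/E(k)$.

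*Proof.* Lift $q$ to the infinite lattice by sharing each entry equally among the shortest representatives of the displacement. This preserves the symmetries and the norm. By $U(2)$ invariance, $q$ is scalar in spin.

Rotate $p$ by $2\pi/3$ in $q(K+p)$. The diagonal entries are invariant, so they have no linear term. Each off-diagonal entry is multiplied by the same primitive cube root of unity as the corresponding entry of $h$. So it has no constant term, and its linear term is a multiple of that of $h$.

The reflection $x_1\mapsto1-x_1$ fixes $K$ and exchanges the sublattices. It equates the two diagonal constants, which we call $a$, and the two multiples, which we call $b$. The reflection $x_2\mapsto-x_2$ gives the same $a,b$ at $-K$. By (11), $a$ is antisymmetric and $b$ is symmetric in $(s,s')$.

Near $K$ we now have, entry by entry,
$$\rho(K+p)=\sum_zq(z)e^{iK\cdot z}\big(e^{ip\cdot z}-1-ip\cdot z\big)-b\big(h(K+p)-p\cdot\nabla h(K)\big),$$
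and likewise near $-K$. This gives (12).

For $\ell<8$, the bounds (13) are immediate. Otherwise we treat the two Dirac points separately. The kernel $(e^{ip\cdot z}-1-ip\cdot z)\phi g$ has norm at most $C|z|^2/\ell$. For $|z|\le\ell$, its prefactor is $(|z|/\ell)^2$ times an $\ell$-symbol. For $|z|>\ell$, bound the three terms separately; a translation costs $(1+|z|/\ell)^2$. Each power of $p$ or $h$ gains $1/\ell$. This proves the last two bounds in (13).

The first bound is immediate if $\ell=\ell'$. Let $\ell\ge2\ell'$, and let $f$ be a column of $\phi g$. Write
$$(af)(s)=\mu(s)f(s)+\int a(s,ds')\big(f(s')-f(s)\big).$$
By (10), the weighted supremum and the weighted total variation of $f$ in time, summed over space, are at most $C$. So the first term contributes $C\|\mu\|_1$.

In the second term, the variation of $f$ at time $v$ counts only if $|s-s'|\ge|s-v|$. Its weighted coefficient is therefore at most
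$$\bar q\int e^{-|s-v|/2\ell'+|s-v|/2\ell}\,ds\le C\ell'\bar q .$$

At fixed $k$, argue in the same way, using $\sup|g(k)|+\operatorname{Var}g(k)\le C$ and $\int|g(k;s)|ds\le C/E(k)$. ∎

## 5. Multiscale expansion with time-dependent couplings

We follow the static scheme of [GM], but cut off only the spatial momentum. In the static theory, symmetry forces the relevant term $\mu$ to vanish. Here it does not vanish, and we control its $L^1$ norm by the variation of $\lambda$.

### 5.1 The recursion

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,3]$ and to $0$ beyond $4$. Put
$$\ell_j=8^{j^2},\qquad\chi_j=\chi(\ell_jE(k)).$$
Thus $\chi_0=1$. The ratio $\ell_{j+1}/\ell_j$ and $\log\ell_{j+1}$ are both at most $C^{j+1}$, while $C^j=\ell_j^{o(1)}$.

Write the interaction in antisymmetrized products of creation and annihilation operators, which matches the convention $\theta(0)=\frac12$. Dyson's expansion and Wick's rule give
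$$Z=\mathbb E_g\,e^{-(\bar\psi,q_0\psi)-U_0}.$$
Here $q_0$ and $U_0$ are symmetric, local in time and linear in $\lambda$, and $U_0$ has degree at least four. Define recursively
$$\Sigma_j=\sum_{i\le j}\chi_iq_i,\qquad G_j=g(1+\Sigma_jg)^{-1},\qquad\Gamma_j=(\chi_j-\chi_{j+1})G_j,$$
$$-\log\mathbb E_{\Gamma_j}e^{-U_j(\psi+\cdot)}=L^2\!\int e_j(s)\,ds+(\bar\psi,q_{j+1}\psi)+U_{j+1}.$$
Again $U_{j+1}$ has degree at least four. The density $e_j$ is defined by pinning a time as in Lemma 6. The kernels and densities make sense without compact support of $\lambda$, and all kernels are symmetric. Let $a_j,b_j,\rho_j,\mu_j$ be the parts of $q_j$ given by Lemma 7.

We use two rules. Covariances add, and
$$\mathbb E_\Gamma\big(e^{-(\bar\psi,q\psi)}\,\cdot\,\big)=e^{\operatorname{Tr}\log(1+q\Gamma)}\,\mathbb E_{\Gamma(1+q\Gamma)^{-1}}(\cdot).$$
The cutoffs commute with every $q_i$. So absorbing $q_{j+1}$ turns the remaining covariance $\chi_{j+1}G_j$ into $\chi_{j+1}G_{j+1}$, and the determinants telescope. On a fixed torus, $\chi_j=0$ for large $j$. With $\Sigma=\sum_i\chi_iq_i$ we obtain
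$$\log Z=\sum_k\operatorname{Tr}\log\big(1+\Sigma(k)g(k)\big)-L^2\sum_j\int e_j(s)\,ds. \tag{14}$$
So far this is an identity of formal power series in $\lambda$.

For the estimates, write $\chi_j-\chi_{j+1}=\sum_\ell f_\ell$, where $f_\ell=\chi(\ell E)-\chi(2\ell E)$ and $\ell\in[\ell_j,\ell_{j+1})$ is dyadic. Choose $\ell$-symbols $\tilde f_\ell$ equal to $1$ on $\operatorname{supp}f_\ell$. Then
$$\Gamma_j=\sum_\ell f_\ell\,g\,Q_\ell,\qquad Q_\ell=\Big(1+\sum_{i\le j}q_i\,\chi_i\tilde f_\ell\,g\Big)^{-1}. \tag{15}$$

### 5.2 Crude locality

Regard the order-$n$ term of a kernel as a measure in its legs and in the $n$ times at which $\lambda$ is evaluated. This measure is invariant under simultaneous time translations. Its *extended norm* is $|\cdot|_\ell$, with these $n$ times included in the time diameter and integrated out.

**Lemma 8.** For a large constant $P$, put $X_j=\ell_{j+1}^P$. The order-$n$ terms of $U_j$, $q_j$ and $e_{j-1}$ have extended norm at most $X_j^{n^2}$ at scale $\ell_j$.

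*Proof.* This is clear for $j=0$. For the inductive step, expand (15) and apply Wick's rule. The order-$n$ output is a sum of at most $C^{(j+1)n^2}$ connected graphs, counting the labels $i$ and $\ell$.

A graph has $p\le n$ vertices, which are terms of $U_j$ or $q_i$ of orders $n_1+\dots+n_p=n$. It has at most $Cn$ lines $\phi g$. Each line is bounded pointwise by $C$, and in weighted integral norm by $C\ell_{j+1}$.

Integrating along a spanning tree bounds the graph by $C^n(C\ell_{j+1})^{p-1}X_j^{\sum n_i^2}$. Since $\sum n_i^2\le n^2-(p-1)$, the total is at most $C^{(j+1)n^2}X_j^{n^2}\le X_{j+1}^{n^2}$ for large $P$. ∎

In particular, $\mu_j$ and $e_{j-1}$ are densities of range $C\ell_j$.

### 5.3 Convergence

Put $r_j=(1+2^{-j})r$. In the next lemma, the constants do not depend on $r$.

**Lemma 9.** There are constants $A,A',C$ such that the following holds for small $r$, with $\gamma_j=A/\ell_j$. On $\|\lambda\|<r_j$, the kernels $U_j,q_j$ are holomorphic and
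$$\|U_j\|_{6\gamma_j,\ell_j}\le A'r(2\cdot6^4)^j\ell_j^{-4},\qquad|q_j|_{\ell_j}\le rC^{j+1}\ell_j^{-2}. \tag{16}$$
On $\|\lambda\|<r_{j+1}$, the density $e_j$ is holomorphic and
$$\|\mu_j\|_1\le rC^{j+1}\ell_j^{-1},\qquad|e_j|\le rC^{j+1}\ell_j^{-4}. \tag{17}$$

*Proof.* The constant $A$ will be fixed below by the free covariance alone. Then (16) holds for $j=0$ with a suitable $A'$. Assume (16) up to $j$.

*The relevant term.* For constant couplings, $a_i$ is an odd function of $s-s'$, so $\mu_i=0$. Lemmas 5(a) and 8 therefore give the bound on $\mu_i$ in (17) for all $i\le j$. By (13),
$$\sum_{i\le j}[q_i\chi_i\tilde f_\ell g]_\ell\le r\sum_{i\ge0}C^{i+1}/\ell_i\le\tfrac14 \tag{18}$$
for small $r$. Thus $[Q_\ell]_\ell\le2$ and $[\Gamma_j]_{\ell_{j+1}}\le C\ell_{j+1}$. Since $\Gamma_j$ satisfies (11), its rows obey the same bound.

*The determinant bound.* Use multilinearity in the columns and (15). Each column is replaced by a column of some $f_\ell g$, at a cost of a factor $2$ and a sum over $\ell$.

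By Wick's rule, the resulting determinant is a time-ordered free expectation of $2n$ creation and annihilation operators. Their one-particle vectors are $1_{E\le4/\ell_j}\delta_x$ for the rows and $f_\ell\delta_{x'}$ for the columns, tensored with the given unit vectors. Coinciding times are averaged over all orderings.

By (9), these vectors have norms at most $C/\ell_j$ and $C/\ell$. The free semigroup is a contraction, so the expectation is at most the product of the norms; compare [BP2]. Summing over dyadic $\ell\ge\ell_j$ gives the determinant bound $\gamma_j=A/\ell_j$.

*The integration.* For small $r$ and all $j$,
$$C\ell_{j+1}\gamma_j^{-2}\|U_j\|_{6\gamma_j,\ell_j}\le rC^{j+1}/\ell_j\le\tfrac14. \tag{19}$$
So Lemma 6 applies at scale $\ell_{j+1}$. It gives the bounds on $e_j$ and $q_{j+1}$ directly from the bound on $U_j$.

Since $U_{j+1}$ has degree at least four, changing the field weight from $\gamma_j$ to $6\gamma_{j+1}$ gains $(6\ell_j/\ell_{j+1})^4$. This reproduces the first bound in (16) with the same $A'$, so no constant grows in the induction. ∎

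### 5.4 The determinants

The bound (18) also holds at fixed $k$. Let $S,S'$ be kernels at momentum $k$ such that the column norms of $Sg$ and $S'g$ sum to at most $\frac12$. Then
$$\operatorname{Tr}\log\big(1+(S+S')g\big)-\operatorname{Tr}\log(1+Sg)=\int_0^1\operatorname{Tr}\Big[S'g\big(1+(S+vS')g\big)^{-1}\Big]dv. \tag{20}$$
The kernel $g(1+(S+vS')g)^{-1}$ is bounded pointwise by $C$. Pinning the first time of $S'$ therefore writes (20) as the integral of a density of size $C\sup_\lambda|S'|$.

Suppose $S,S'$ are built from the $q_i$ with $\ell_i\le4/E(k)$. Then this density has range $C/E(k)$. This follows from Lemma 8 and the same spanning-tree bound, since $g(k)$ decays at rate $E(k)$.

Take $S=0$ and $S'=\Sigma(k)$, and use Lemma 5(c). The right side of (14) then converges for compactly supported $\lambda$ with $\|\lambda\|<r$. Since $z\mapsto Z(z\lambda)$ is entire, (14) holds as an identity of functions on this ball. In particular $Z\ne0$ there.

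### 5.5 Proof of Proposition 3(a)

Run the same recursion for constant couplings on the time circle of length $\beta\ge L$, with antiperiodic kernels. Three things change.

* The covariance is the antiperiodic sum of images of (8).
* The determinant bound follows from Hölder's inequality for Schatten norms, in place of contractivity.
* The integral defining $\mu$ is taken over $|s'-s|\le\beta/2$. It vanishes by oddness, so Lemmas 5 and 8 are not needed.

It follows that $\beta^{-1}\log\operatorname{Tr}e^{-\beta(H_0+zW)}$ is holomorphic on $|z|<2$ and bounded by $CL^2$. It converges for real $z$. By Vitali's theorem it converges on the disc to a holomorphic function $-\mathcal E(z)$.

By Rellich's theorem [K], the eigenvalues of $H_0+zW$, counted with multiplicity, are holomorphic functions $\mathcal E_i(z)$ on a connected complex neighbourhood of $[0,1]$. The eigenvectors can be chosen analytic too. Let $\mathcal E_1$ be the branch that is lowest at $z=0$. Then $\mathcal E=\mathcal E_1$ near $0$, and hence on the whole neighbourhood.

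On the other hand,
$$\limsup_{\beta\to\infty}\beta^{-1}\log\Big|\sum_ie^{-\beta\mathcal E_i}\Big|=-\min_i\operatorname{Re}\mathcal E_i .$$
So $\operatorname{Re}(\mathcal E_i-\mathcal E_1)\ge0$ on the neighbourhood. For $i\ne1$ this harmonic function is positive at $0$. By the minimum principle it is positive everywhere. ∎

## 6. The loop cancellation: proof of Proposition 3(b)

Assume $\|w_\pm\|\le1$, and fix a large integer $m$. We split (14) into a part of range $C\ell_m$ and a remainder of second order in the terms that are irrelevant at scale $\ell_m$.

### Step 1: a parameter for the irrelevant terms

Once $U_m$ and $q_0,\dots,q_m$ have been constructed, make the replacements
$$U_m\to\zeta U_m,\qquad q_i\to a_i+b_ih+\zeta\rho_i\quad(i\le m),$$
and continue the recursion from step $m$. The value $\zeta=1$ gives the original expansion.

Let $|\zeta|\le\zeta_m:=\ell_m/C_1^m$. The induction of Lemma 9 continues, with the bounds on $U_j,e_j$ for $j\ge m$ and on $q_j,\mu_j$ for $j>m$ multiplied by $\zeta_m$. Indeed, by (13), the additional contributions to (18) and (19) are at most
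$$\zeta_m\Big(\frac C{\ell_m}\sum_{i\le m}\ell_i^2|q_i|_{\ell_i}+r\sum_{i\ge m}\frac{C^{i+1}}{\ell_i}\Big)\le\frac{\zeta_m\,rC^m}{\ell_m}\le\frac14$$
if $C_1$ is large. The same estimate holds at fixed $k$ with $E(k)\le4/\ell_m$.

The replacements increase extended norms by at most a factor $C\ell_m^2$, so Lemma 8 holds with a larger $P$. Everything is holomorphic in $\zeta$. We take $m$ large enough that $\zeta_m\ge2$.

For $E(k)\le4/\ell_m$, write the modified $\Sigma(k)$ as $S+S'(\zeta)$, where
$$S=\sum_{i\le m}\chi_i(a_i+b_ih),\qquad S'(\zeta)=\zeta\sum_{i\le m}\chi_i\rho_i+\sum_{i>m}\chi_iq_i(\zeta).$$
By (12) and (16), $|S|\le C$ and $|S'|\le\zeta_mC^m\ell_m^{-2}$. Let $F^k(\zeta)$ be the density of (20) for this pair.

### Step 2: terms of order at least two in $\zeta$

The densities $F^k(\zeta)$ and $e_j(\zeta)$, $j\ge m$, vanish at $\zeta=0$. Subtract their linear terms in $\zeta$ and set $\zeta=1$. Cauchy's estimate gains a factor $2\zeta_m^{-2}$ and preserves the ranges. Therefore:

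* the remainder of $F^k$ has size $C^m\ell_m^{-3}$ and range $C/E(k)$;
* the remainder of $e_j$ has size $C^j\ell_m^{-1}\ell_j^{-4}$ and range $C\ell_{j+1}$.

By Lemma 5(b) and (9), their total contribution to $|\partial_{w_+}\partial_{w_-}\log Z|$ is at most
$$C^m\ell_m^{-3}\sum_{E(k)\le4/\ell_m}\frac{\log(C/E(k))}{E(k)}+L^2\ell_m^{-1}\sum_{j\ge m}C^j\ell_j^{-3}\le C^mL^2\ell_m^{-4}. \tag{21}$$

### Step 3: everything else has short range

The remaining terms of (14) are:

1. the $e_j$ with $j<m$, and the determinants with $E(k)>4/\ell_m$;
2. the terms $\operatorname{Tr}\log(1+Sg)$ with $E(k)\le4/\ell_m$;
3. the terms of $F^k(\zeta)$ and of $e_j(\zeta)$, $j\ge m$, that are linear in $\zeta$.

Their sum is $L^2\int F\,ds$ for a density $F$. By the bounds above, $F$ has size at most $C^m$. We claim that it has range $C\ell_m$. For the terms of type 1 this is already known.

Terms of types 2 and 3 contain propagators of arbitrarily long range, but their graphs have a special form. There is one central vertex, which is $S$, some $\rho_i$ with $i\le m$, or $U_m$. Its legs are joined in pairs by chains
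$$g\,S\,g\cdots S\,g,$$
each at a single momentum $k$ and multiplied by a scalar cutoff. This is because, at first order in $\zeta$, the recursion only contracts legs of a single $U_m$, using $g(1+Sg)^{-1}$.

The kernel $S(k)$ commutes with $P_\pm(k)$. So each chain is the sum of a chain entirely in the upper band and a chain entirely in the lower band. By (8), all propagators in such a chain point in the same direction of time.

**A chain therefore vanishes unless the total time length of its propagators is at most the distance between its endpoints plus the total length of its $S$ kernels.** This is the cancellation.

Consider a graph of order $n$ in $\lambda$. It has at most $n$ vertices. Let $D$ be the sum of their time diameters, including the times at which $\lambda$ is evaluated. By the cancellation, all times in the graph lie within $CD$ of the pinned time.

Bound each $g(k;s)$ by $1$. For fixed relative coordinates within each vertex, integrating the time positions of the vertices gives at most $(1+CD)^n$. The normalized momentum sums, including the sums over scale labels, cost at most $C$ per chain, because $\sum_jL^{-2}\sum_k\chi_j(k)\le C$ by (9). There are at most $C^{(m+1)n^2}$ graph types. For large $C'$,
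$$(1+CD)^n\,e^{CD/(C'\ell_m)}\le(Cn\ell_m)^n\,e^{D/2\ell_m}.$$
The last exponential is the product of the time weights in the extended norms of the vertices. Lemma 8 now bounds the weighted order-$n$ kernel of $F$ by $(C'\ell_m)^{Cn^2}$. This proves the claim.

### Step 4: choice of $m$

Lemma 5(b), applied to $F$, and (21) give
$$|\partial_{w_+}\partial_{w_-}\log Z|\le C_NC^mL^2\Big[\ell_m^{-4}+\ell_m\Big(1+\frac T{\ell_m\log\ell_m}\Big)^{-N}\Big].$$
For bounded $T$, keep $m$ fixed. For large $T$, choose $\delta\in(0,1)$ with $4(1-\delta)>\nu$, and let $m$ be maximal with $\ell_m\le T^{1-\delta}$. Then $C^m=T^{o(1)}$ and $\ell_m=T^{1-\delta-o(1)}$. For large $N$, the right side is at most $C_\nu L^2T^{-\nu}$.

This proves Proposition 3, and with it Theorems 1 and 2. ∎
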